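\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Zam}{Remark}[section]
\newtheorem{Hyp}{Conjecture}[section]

\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\mes}{\operatorname{mes}}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Zaremba's conjecture for interval exchanges and square-tiled surfaces of genus at least two}
\author{Claude}
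\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zaremba's conjecture asks for a badly approximable cyclic rotation of $n$ points, for every $n$. A rotation is an exchange of two intervals and has genus one. We prove the corresponding statement for every permutation of genus at least two and all large $n$, with no exceptional set. We also prove that every connected component of every stratum of Abelian differentials of genus at least two contains, for all large $n$, a surface tiled by $n$ squares whose Zaremba index is $\gg n$.

Bibliography: 22 titles.
\end{abstract}

\section{Introduction}

Let $\pi$ be an irreducible permutation of $\{1,\ldots,d\}$, that is, one which preserves no set $\{1,\ldots,k\}$ with $k<d$. Let $\lambda$ be a vector with $d$ positive coordinates and sum $|\lambda|$. The \emph{interval exchange} $T=T_{\pi,\lambda}$ cuts $[0,|\lambda|)$ into consecutive half-open intervals of lengths $\lambda_1,\ldots,\lambda_d$ and moves the $\alpha$-th interval to the position $\pi(\alpha)$. Put
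$$
\Omega_{\alpha\beta}=-\Omega_{\beta\alpha}=1\quad\mbox{if }\alpha<\beta\mbox{ and }\pi(\alpha)>\pi(\beta),
$$
and let the other entries of $\Omega$ be zero. The rank of $\Omega$ is $2g$, where $g$ is called the \emph{genus} of $\pi$.

Suppose that $\lambda\in\N^d$ and $|\lambda|=n$. Then $T$ permutes $n$ unit intervals. We call $T$ \emph{cyclic} if this permutation is an $n$-cycle. Let $P$ be the set of the $d-1$ inner endpoints of the exchanged intervals, and let $P'$ be the same set for their images. We call $T$ \emph{$c$-badly approximable} if $\min\lambda_\alpha\ge cn$ and
\begin{equation}\label{bad}
|T^k(p')-p|\ge\frac{cn}{k+1}\qquad\mbox{for all }p\in P,\ p'\in P',\ 0\le k\le cn.
\end{equation}

\begin{Hyp}[Zaremba \cite{Zaremba}]\label{zar}
There is a constant $A$ such that every $n\ge2$ is the denominator of a reduced fraction $a/n\in(0,1)$ with no partial quotient larger than $A$.
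\end{Hyp}

For $d=2$ we have $T(x)=x+a\bmod n$. This map is cyclic when $(a,n)=1$, and \eqref{bad} then amounts to a bound for the partial quotients of $a/n$. So Conjecture \ref{zar} says that, for $d=2$ and some $c>0$, every large $n$ is the length of a cyclic $c$-badly approximable exchange. Bourgain and Kontorovich \cite{BK} proved this for almost all $n$; see also \cite{FK,Huang}. Proofs for prime $n$ and for all $n$ have been put forward in the preprints \cite{Shkredov,Zhang}. They rest on expansion in $SL_2(\Z/n\Z)$ and are not used here.

The same question arises for every $\pi$. Exchanges with \emph{real} lengths which satisfy \eqref{bad} for all $k$ correspond to bounded Teichm\"uller rays \cite{HMU} and form a set of full Hausdorff dimension \cite{KW,CCM}. Rounding such an exchange to integers with a prescribed sum $n$ guarantees \eqref{bad} only for $k\ll\sqrt n$. Cyclic integer exchanges, the subject of a problem of Arnold, were counted in \cite{PR,DGZZ} without any Diophantine condition. To our knowledge, the question for $g\ge2$ has not been treated before. The next theorem answers it.

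\begin{Th}\label{main}
Let $\pi$ be an irreducible permutation of genus $g\ge2$ and let $\epsilon_0>0$. There is $c>0$ such that, for every sufficiently large $n$, at least $n^{d-1-\epsilon_0}$ vectors $\lambda\in\N^d$ with $|\lambda|=n$ give a cyclic $c$-badly approximable exchange $T_{\pi,\lambda}$.
\end{Th}

\begin{Zam}
The simplest case is that of four intervals taken in reverse order. The exponent $d-1$ cannot be raised, since there are only $\binom{n-1}{d-1}$ vectors $\lambda$ in all.
\end{Zam}

Let $M$ be a translation surface glued from $n$ unit squares. Define its \emph{Zaremba index} by
$$
\rho(M)=\min\ \max(1,|x|)\max(1,|y|),
$$
where $(x,y)$ runs over the holonomy vectors of the saddle connections. For the marked torus $\R^2/\langle(n,0),(a,1)\rangle$ this is the figure of merit from the theory of good lattice points. The condition $(a,n)=1$ says that the squares, which form one horizontal band, also form one vertical band. Conjecture \ref{zar} asks for such a torus with $\rho\gg n$.

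\begin{Th}\label{main2}
Let $\mathcal C$ be a connected component, of complex dimension $d$, of a stratum of Abelian differentials of genus $g\ge2$, and let $\epsilon_0>0$. There is $c>0$ such that, for every sufficiently large $n$, the component $\mathcal C$ contains at least $n^{d-1-\epsilon_0}$ surfaces $M$ with $n$ squares, one horizontal band, one vertical band and
$$\rho(M)\ge cn.$$
\end{Th}

\begin{Zam}
The proof needs $\operatorname{rank}\Omega\ge4$ and gives nothing in genus one. We do not compute $c$.
\end{Zam}

Both theorems follow from Theorem \ref{arith}, which represents every large integer by a product of Rauzy--Veech matrices from a finite set. We apply the circle method to an ensemble of such products, as in \cite{BK}. On each group of arcs we cut off a factor whose size is adapted to those arcs, and reduce the estimate to counting coincidences. This technique is taken from \cite{BK} and from Frolenkov and Kan \cite{FK}. In genus at least two it can be made to bound the $L^1$-norm of the trigonometric sum, and for this reason no $n$ is lost. The main term comes from one extra factor inside the ensemble, so that no spectral gap is required.

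The auxiliary Theorem \ref{alphabet}, which supplies the alphabet, is proved in \S\ref{hensley}.

\section{Notation}

We write $e(x)=\exp(2\pi ix)$ and $\T=\R/\Z$. The standard basis of $\Z^d$ is $e_1,\ldots,e_d$, the scalar product is $\langle x,y\rangle$, and $\omega(x,y)=\langle x,\Omega y\rangle$. For a vector $x$ and a matrix $\gamma$, the symbols $|x|$ and $\|\gamma\|$ denote the sum of the absolute values of the entries. The distance from $x$ to $\Z^d$ is $\|x\|_\T$. An integer vector is \emph{primitive} if its coordinates have no common divisor. Probability and expectation are $\PP$ and $\EE$.

We fix, in this order, $\pi$ of genus $g\ge2$, a loop $\eta$, a vector $u_0$, a small $\epsilon>0$ and a large integer $R_0$. The number $n$ is large in terms of all of them. In \S\S\ref{rows}--\ref{integrals} the constants in $\ll$, $\asymp$ and $O(\cdot)$ may depend on $\pi,\eta,u_0,\epsilon$, but never on $R_0$ or $n$. In an exponent $O(\epsilon)$ the constant depends only on $\pi$ and $\eta$.

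\section{Rauzy--Veech induction and its properties}

A vertex of the Rauzy diagram is an irreducible pair of orderings of the letters $1,\ldots,d$, called the top and bottom rows. We regard $\pi$ as the vertex whose rows list the intervals before and after the exchange. Two arrows leave each vertex. Along the \emph{top} arrow the last letter $\alpha$ of the top row wins, the last letter $\beta$ of the bottom row loses, and $\beta$ is moved to the place immediately after $\alpha$ in the bottom row. The \emph{bottom} arrow is defined by interchanging the rows.

The matrix of an arrow with winner $\alpha$ and loser $\beta$ is $I+E_{\alpha\beta}$. The matrix of a path is the product of the matrices of its arrows, from left to right, and is denoted by the same letter as the path. A \emph{loop} is a path from $\pi$ to $\pi$.

Each vertex $\pi'$ has its own matrix $\Omega_{\pi'}$. Let $\Theta_{\pi'}$ be the open cone of those $\tau\in\R^d$ whose first $d-1$ partial sums are positive along the top row and negative along the bottom row. Put $\Theta=\Theta_\pi$. The next lemma collects classical facts; see \cite{Veech,Viana,Yoccoz}.

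\begin{Le}\label{facts}
Let $\gamma$ be a path from $\pi$ to $\pi'$.
\begin{enumerate}
\item[(a)] There is a path from $\pi'$ to $\pi$. Exactly one arrow of each type ends at $\pi'$.
\item[(b)] The induction applied to $\lambda$ begins with $\gamma$ if and only if $\lambda=\gamma w$ with $w>0$. These $\lambda$ occupy the proportion $\prod_\alpha|\gamma e_\alpha|^{-1}$ of the unit simplex. For them $T_{\pi',w}$ is the first return map of $T_{\pi,\lambda}$ to $[0,|w|)$. Its $\alpha$-th interval returns after $|\gamma e_\alpha|$ steps, with an itinerary which depends only on $\gamma$ and $\alpha$.
\item[(c)] One has $\gamma^t\Omega\gamma=\Omega_{\pi'}$. Loops act on $\ker\Omega$ through a finite group (they permute the singular points).
\item[(d)] If $\kappa$ is an arrow from $\pi'$ to $\pi''$, then $\kappa^{-1}\Theta_{\pi'}\subseteq\Theta_{\pi''}$. On $\kappa^{-1}\Theta_{\pi'}$ the sum of all coordinates is negative for a top arrow and positive for a bottom arrow.
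\item[(e)] Let $\lambda>0$, $\tau\in\Theta$ and $h=-\Omega\tau$. Then $h>0$, and rectangles of sizes $\lambda_\alpha\times h_\alpha$ glue to a translation surface $M(\lambda,\tau)$ with a finite set of singular (or marked) points. It varies continuously in a stratum, and its relative periods are generated by the vectors $(\lambda_\alpha,\tau_\alpha)$. The first return map of the vertical flow to the base $[0,|\lambda|)$ is $T_{\pi,\lambda}$. A singular point lies vertically above each point of $P$, and below each point of $P'$, at a distance in $(0,|\tau|]$. If $\gamma$ is a loop and $w>0$, then $M(\gamma w,\tau)=M(w,\gamma^{-1}\tau)$.
\item[(f)] Every translation surface without vertical saddle connections arises as in (e) from some irreducible permutation.
\end{enumerate}
\end{Le}

\begin{Le}[Avila, Gou\"ezel, Yoccoz {\cite[\S4]{AGY}}]\label{eta}
There is a loop $\eta$ with positive matrix such that $\eta^{-1}(\overline\Theta\setminus\{0\})\subset\Theta$.
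\end{Le}

Fix $\eta$ and put $\K=\eta^{-1}\overline\Theta$. This cone is closed and $\K\setminus\{0\}\subset\Theta$. By compactness,
\begin{equation}\label{tau-h}
|\Omega\tau|\asymp|\tau|\qquad(\tau\in\K).
\end{equation}
We call a loop \emph{framed} if it is $\eta$ or has the form $\eta\kappa\eta$, where $\kappa$ is a loop, possibly empty. A product of framed loops is framed. If $b$ is the largest ratio of two entries of $\eta$, then the ratio of two entries of a framed loop is at most $b^2$.

\begin{Th}\label{arith}
Let $u_0\in\N^d$ be primitive and let $\epsilon_0>0$. There is a finite set $\F$ of framed loops such that, for every large $n$, at least $n^{d-1-\epsilon_0}$ distinct vectors of the form
\begin{equation}\label{lambda}
\lambda=\gamma_1\cdots\gamma_se_1,\qquad \gamma_1,\ldots,\gamma_s\in\F,
\end{equation}
satisfy $\langle u_0,\lambda\rangle=n$.
\end{Th}

Most factors in \eqref{lambda} will come from the following alphabet.

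\begin{Th}\label{alphabet}
There is $c_0\in(0,\frac15]$, depending only on $\pi$ and $\eta$, with the following property. For every $\epsilon>0$ there are $X\ge2$ and a finite set $\A$ of framed loops such that:
\begin{enumerate}
\item[(a)] $\#\A\ge X^{d-\epsilon}$, and no element of $\A$ is a beginning or an end of another;
\item[(b)] $X^{(1-\epsilon)\ell}\le\|\gamma\|\le X^{(1+\epsilon)\ell}$ for all $\ell\ge1$ and $\gamma\in\A^\ell$;
\item[(c)] for $\gamma\in\A^\ell$ and any positive vectors $x,y$, the angle between $\gamma^tx$ and $\gamma^ty$ is $O(X^{-c_0\ell})$.
\end{enumerate}
\end{Th}

From now on $X$ and $\A$ are fixed, and $w_0=\eta e_1$. By Lemma \ref{facts}(b) and Theorem \ref{alphabet}(a),
\begin{equation}\label{inj}
(\gamma,w)\mapsto\gamma w\quad\mbox{is injective on }\A^\ell\times\N^d.
\end{equation}

\section{Distribution of the vectors $\gamma^tu$}\label{rows}

We need a counterpart of \eqref{inj} for the transposed matrices. Since $\operatorname{rank}\Omega\ge4$, there is a projection $\pr:\Z^d\to\Z^4$ onto four of the coordinates such that $\pr\circ\,\Omega$ has rank $4$.

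\begin{Le}\label{row}
There is $k_0\ge1$ such that the vector $u_*=(\eta^{k_0})^tu_0$ satisfies
$$
\#\{\gamma\in\A^\ell:\ \pr(\gamma^tu_*)=x\}\ll X^{(1+\epsilon)(d-4)\ell}
$$
for all $\ell\ge1$ and $x\in\Z^4$.
\end{Le}

\begin{proof}
The open cones $\gamma^{-1}\Theta$, $\gamma\in\A$, lie in $\K$ and are pairwise disjoint. Indeed, read two different elements of $\A$ backwards. They part at some vertex, which they enter by arrows of different types, and Lemma \ref{facts}(d) applies.

By Lemma \ref{facts}(c) we have $\gamma^t\Omega=\Omega\gamma^{-1}$ for every loop $\gamma$. The action of $\gamma^t$ on $\R^d/\Omega\R^d$ is dual to the action of $\gamma$ on $\ker\Omega$. Hence the vectors $\gamma^tu_0$ lie in finitely many cosets of $\Omega\Z^d$, which are permuted by the transposed loops. Let $\mathcal E$ be a set of representatives of these cosets. For $\gamma\in\A$ and $z\in\mathcal E$ fix $z'\in\mathcal E$ and $f(\gamma,z)\in\Z^d$ with $\gamma^tz=z'-\Omega f(\gamma,z)$. Then
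\begin{equation}\label{affine}
\gamma^t(z-\Omega\tau)=z'-\Omega\tau',\qquad \tau'=\gamma^{-1}\tau+f(\gamma,z).
\end{equation}
There are finitely many vectors $f(\gamma,z)$, and the closed cone $\gamma^{-1}\K$ lies in the open cone $\gamma^{-1}\Theta$ apart from its vertex. So there is $C$ such that
\begin{equation}\label{pingpong}
\tau\in\K,\ |\tau|\ge C\quad\Longrightarrow\quad\tau'\in\gamma^{-1}\Theta\subset\K.
\end{equation}

We now choose $k_0$. Let $h_\infty$ be the Perron vector of $\eta^t$. For $\tau\in\Theta$ it is the limiting direction of $(\eta^t)^k(-\Omega\tau)=-\Omega\eta^{-k}\tau$. By \eqref{tau-h} and compactness, $h_\infty=-\Omega\tau_\infty$ for some non-zero $\tau_\infty\in\eta^{-1}\K$. This is an interior point of $\K$.

As $k\to\infty$ we have $(\eta^t)^ku_0=t_k(h_\infty+o(1))$ with $t_k\to\infty$. For a suitable $z\in\mathcal E$, the integer solutions $\tau$ of $(\eta^t)^ku_0=z-\Omega\tau$ form a coset of the lattice $\ker\Omega\cap\Z^d$, which spans $\ker\Omega$. One of them therefore equals $t_k(\tau_\infty+o(1))$. Thus for large $k_0$
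$$u_*=z_*-\Omega\tau_*,\qquad z_*\in\mathcal E,\quad\tau_*\in\K\cap\Z^d.$$
We take $k_0$ so large that $z\in\mathcal E$ and $|z-\Omega\tau|\ge|u_*|$ imply $|\tau|\ge C$.

Given $\gamma=\gamma_1\cdots\gamma_\ell\in\A^\ell$, apply \eqref{affine} with $\gamma_1,\ldots,\gamma_\ell$ in turn, starting from $(z_*,\tau_*)$. The norm of the positive vector $z-\Omega\tau$ never decreases, so \eqref{pingpong} applies at each step. We arrive at a pair $(z,\tau)$ with $\gamma^tu_*=z-\Omega\tau$ and $\tau\in\gamma_\ell^{-1}\Theta$. This pair determines $\gamma_\ell$, then the preceding pair, and so the whole word. By \eqref{tau-h}, $|\tau|\ll X^{(1+\epsilon)\ell}$. The condition $\pr(z-\Omega\tau)=x$ imposes four independent linear equations on $\tau$, and the bound follows.
\end{proof}

\section{Solutions of a congruence}

Let $G\subset SL_d(\Z)$ be the group generated by the loops. It preserves $\omega$. A \emph{root} is a vector of the orbit $Ge_1$. For $v\in\Z^d$ put $D_vx=x+\omega(v,x)v$. The next lemma is known (see \cite{AMY,GR}), and the proof of the one after it follows the theory of vanishing lattices \cite{Janssen}. We prove both for completeness.

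\begin{Le}\label{twist}
The group $G$ contains $D_{e_1},\ldots,D_{e_d}$. There is a loop with matrix $I+N$, where $N\ne0$ has non-negative entries and $N^2=0$.
\end{Le}

\begin{proof}
Suppose that $\alpha$ is last in the top row of a vertex $\pi'$. Follow top arrows until each letter $\beta$ standing after $\alpha$ in the bottom row has lost once. We return to $\pi'$, and the matrix of this cycle is $I+\sum_\beta E_{\alpha\beta}$. This is the map $x\mapsto x-(\Omega_{\pi'}x)_\alpha e_\alpha$. For the bottom row the sign is opposite. Taking $\pi'=\pi$ gives the second assertion.

Every letter $\alpha$ loses somewhere along $\eta$. Let $\gamma$ be a shortest path from $\pi$ to a vertex $\pi'$ at which $\alpha$ is last in a row. Then $\alpha$ does not lose along $\gamma$, so $\gamma e_\alpha=e_\alpha$. Let $\kappa$ be the above cycle at $\pi'$, and let $\gamma'$ lead from $\pi'$ to $\pi$. By Lemma \ref{facts}(c), $D_{e_\alpha}^{\pm1}=\gamma\kappa\gamma^{-1}=(\gamma\kappa\gamma')(\gamma\gamma')^{-1}\in G$.
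\end{proof}

Join $\alpha$ and $\beta$ by an edge if $\Omega_{\alpha\beta}\ne0$. This graph is connected because $\pi$ is irreducible.

\begin{Le}\label{roots}
Let $\Omega_{\alpha\beta}=1$. If $v\in\Z^d$ is congruent to $e_\alpha$, $e_\beta$ or $e_\alpha+e_\beta$ modulo $2$, and $\Omega v$ is primitive, then $v$ is a root.
\end{Le}

\begin{proof}
Put $E=\Z e_\alpha+\Z e_\beta$. Then $\Z^d=E\oplus F$, where $F$ is the $\omega$-orthogonal complement of $E$. The maps $D_{e_\alpha},D_{e_\beta}$ fix $F$ and generate $SL(E)$. Applying this remark to all edges, we see that all the vectors $\pm e_1,\ldots,\pm e_d$ are roots. Also $D_r\in G$ for every root $r$.

Let $\alpha=\alpha_0,\alpha_1,\ldots,\alpha_k$ be a shortest path in the graph from $\alpha$ to another letter, and put $r_j=e_{\alpha_1}+\ldots+e_{\alpha_j}$. For $j\ge2$ we have $r_j=D_{e_{\alpha_j}}^{\pm1}r_{j-1}$, so each $r_j$ is a root. Its $E$-component is primitive, since $\omega(e_\alpha,r_j)=\pm1$. All such roots, together with $e_\alpha$, generate $\Z^d$. So their $F$-components generate $F$.

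Let $f$ be one of these components. Using $SL(E)$ and a change of sign, we find that $e_\alpha+f$ and $e_\alpha-f$ are roots. Hence $G$ contains the map $V_f=D_{e_\alpha+f}D_{e_\alpha-f}^{-1}$, which is given by
$$V_fx=x+2\omega(e_\alpha,x)f+2\omega(f,x)e_\alpha.$$
Since $V_fV_{f'}=D_{e_\alpha}^{4\omega(f,f')}V_{f+f'}$, we get $V_f\in G$ for all $f\in F$.

By means of $SL(E)$ bring $v$ to the form $me_\beta+2f$ with $m$ odd. The functional $\omega(\cdot,v)$ maps $\Z^d$ onto $\Z$, so $(m,\omega(f_1,f))=1$ for some $f_1\in F$. The vector $V_{f_1}v$ has the primitive $E$-component $4\omega(f_1,f)e_\alpha+me_\beta$, and its $F$-component lies in $2F$. An element of $SL(E)$ takes it to $e_\beta+2f_2$, and $V_{-f_2}$ takes this to $e_\beta$.
\end{proof}

Put $Q=R_0!$ and let $G_Q$ be the image of $G$ modulo $Q$. As $G_Q$ is finite, each of its elements is represented by a loop. Fix a set $\mathcal X$ of such loops, one for each element.

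\begin{Le}\label{local}
Let $y\in\Z^d$ be primitive, let $z$ be a root, and let $\xi$ be uniformly distributed on $\mathcal X$. Then, for every integer $n$,
$$\PP\bigl(\langle y,\xi z\rangle\equiv n\!\!\pmod Q\bigr)\gg Q^{-1}.$$
\end{Le}

\begin{proof}
The vector $\xi z$ is uniformly distributed over the classes modulo $Q$ which contain a root. There are at most $Q^d$ of them. So it is enough to find $\gg Q^{d-1}$ such classes $v$ with $\langle y,v\rangle\equiv n$.

Choose $\alpha,\beta$ with $\Omega_{\alpha\beta}=1$ such that $y_\alpha$ or $y_\beta$ is odd. One of the vectors $e_\alpha$, $e_\beta$, $e_\alpha+e_\beta$, say $v_0$, satisfies $\langle y,v_0\rangle\equiv n\pmod 2$. Consider the classes $v$ modulo $Q$ with
$$
\langle y,v\rangle\equiv n\!\!\pmod Q,\qquad v\equiv v_0\!\!\pmod2,\qquad\Omega v\not\equiv0\!\!\pmod p\ \mbox{ for all odd }p\mid Q.
$$
Let $r_p$ be the rank of $\Omega$ modulo $p$. Then $r_p\ge2$ for all $p$, and $r_p\ge4$ for all but finitely many $p$. By the Chinese remainder theorem the number of our classes is at least
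$$Q^{d-1}2^{1-d}\prod_{p>2}(1-p^{1-r_p})\gg Q^{d-1}.$$

In each class choose $v$ with $\omega(e_\alpha,v)\ne0$. Adding a multiple of $Qe_\alpha$, make $\omega(e_\beta,v)$ congruent to $1$ modulo every prime which divides $\omega(e_\alpha,v)$ but not $Q$. Since $\Omega v_0\not\equiv0\pmod2$, the vector $\Omega v$ is now primitive. By Lemma \ref{roots}, $v$ is a root.
\end{proof}

\section{Construction of the ensemble}

The entries of the matrices of $\A^\ell$ lie in $[1,X^{2\ell}]$. Sort the logarithms of the entries into intervals of length $1/\ell$, and let $\Xi_\ell\subseteq\A^\ell$ be a largest class. Corresponding entries of two matrices of $\Xi_\ell$ differ by a factor of at most $\exp(1/\ell)$, and
\begin{equation}\label{Xi}
\#\Xi_\ell\ge X^{(d-\epsilon)\ell}(2\ell^2\log X+1)^{-d^2}.
\end{equation}
Put
$$m_1=\Bigl[\frac{0.3\log n}{\log X}\Bigr],\qquad m_2=\Bigl[\frac{(0.7-2\epsilon)\log n}{\log X}\Bigr],$$
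and write $m_i=1+2+\ldots+2^{J_i-1}+r_i$ with $2^{J_i}\le r_i<3\cdot2^{J_i}$. Define
$$
\LL=\Xi_1\Xi_2\Xi_4\cdots\Xi_{2^{J_1-1}}\Xi_{r_1},\qquad
\RR=\Xi_{r_2}\Xi_{2^{J_2-1}}\cdots\Xi_4\Xi_2\Xi_1.
$$
A \emph{segment} is a product of consecutive factors of $\LL$ or of $\RR$. If its words have $\ell$ letters from $\A$, then its \emph{size} is $X^\ell$.

\begin{Le}\label{segment}
Let $\gamma$ be uniformly distributed on a segment $\mathcal S$ of size $Y$. Then $\#\mathcal S\gg Y^{d-2\epsilon}$, and all entries of all matrices of $\mathcal S$ are within a bounded factor of one another. For all $v\in\Z^d$ and $x\in\Z^4$,
\begin{equation}\label{flat}
\PP(\gamma w_0=v)\ll Y^{-d+2\epsilon},\qquad\PP\bigl(\pr(\gamma^tu_*)=x\bigr)\ll Y^{-4+d\epsilon}.
\end{equation}
\end{Le}

\begin{proof}
Let $Y=X^\ell$. The segment has at most $1+\log_2\ell$ factors, so the total loss in \eqref{Xi} is $\exp(O(\log^22\ell))\ll Y^\epsilon$. The matrices are positive and the reciprocals of the lengths of the factors sum to at most $2$. So corresponding entries of two products differ by a factor of at most $\exp(2)$. The entries of one product are comparable because it is framed. Now \eqref{flat} follows from \eqref{inj} and Lemma \ref{row}.
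\end{proof}

We place one more factor between $\LL$ and $\RR$. With $N$ from Lemma \ref{twist}, put
$$
B=R_0^3Q\max_{\xi\in\mathcal X}(\|\xi\|+\|\xi N\|),\qquad L_\xi=\frac{B}{Q\|\xi N\|}\ge R_0^3.
$$
For $\gamma_L\in\LL$, $\gamma_R\in\RR$ and $j\ge1$ consider the vectors
$$y=(\gamma_L\eta^j)^tu_*,\qquad z=\eta\gamma_Rw_0.$$
The first is primitive, the second is a root, and each has comparable coordinates. For $j=1$ we have $|y||z|\ll n^{1-\epsilon}$. As $j$ grows, $|y|$ tends to infinity by steps of bounded ratio. By Lemma \ref{segment} we can therefore fix $j=j(n)$ so that $B|y||z|\asymp n$ for all $\gamma_L,\gamma_R$. For $\xi\in\mathcal X$ and $k\in\N$ let
$$\mu=\eta^j\xi(I+N)^{Qk}\eta=\eta^j(\xi+Qk\,\xi N)\eta.$$
Then
\begin{equation}\label{x}
\mathbf x:=\langle u_*,\gamma_L\mu\gamma_Rw_0\rangle=x_0+\frac{k}{L_\xi}x_1,\qquad \mathbf x\equiv x_0\!\!\pmod Q,
\end{equation}
where
$$x_0=\langle y,\xi z\rangle\ll\frac n{R_0^3},\qquad x_1=\frac{B\langle y,\xi Nz\rangle}{\|\xi N\|}\asymp n.$$
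Let $C_1$, independent of $R_0$, be such that $C_1^{-1}\le x_1/n\le C_1$. Fix a smooth probability density $\varphi$ with compact support in $(0,\infty)$ which is positive on $[(2C_1)^{-1},C_1]$.

The \emph{ensemble} is the random product $\gamma_L\mu\gamma_R$. Here $\gamma_L,\gamma_R,\xi$ are independent and uniform, and, given these, $k$ has probability proportional to $\varphi(k/L_\xi)$. Thus $\mu$ and the factors from the sets $\Xi_\ell$ are mutually independent. Since $\|\xi+Qk\,\xi N\|\asymp B$, all entries of all the matrices $\mu$ are comparable, and $\mathbf x\asymp n$.

\section{Estimates of trigonometric sums}

Put $S_n(\theta)=\EE\,e(\theta\mathbf x)$, so that
\begin{equation}\label{circle}
\PP(\mathbf x=n)=\int_\T S_n(\theta)e(-n\theta)\,d\theta.
\end{equation}
Cut the ensemble between two of its independent factors, $\gamma_L\mu\gamma_R=\gamma'\gamma''$, and put
$$u=(\gamma')^tu_*,\qquad v=\gamma''w_0.$$
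Then $u$ and $v$ are independent, $u$ is primitive, and $\mathbf x=\langle u,v\rangle$. There are numbers $U,W\ge1$ with $UW\asymp n$ such that all coordinates of $u$ are $\asymp U$ and all coordinates of $v$ are $\asymp W$. Let $u'$ be an independent copy of $u$. The following lemma is a $d$-dimensional form of an inequality used in \cite{BK,FK}.

\begin{Le}\label{CS}
For every measurable $Z\subseteq\T$,
$$
\Bigl(\int_Z|S_n(\theta)|\,d\theta\Bigr)^2\ll W^d\max_{w}\PP(v=w)\cdot\mathcal N(Z),
$$
where
$$\mathcal N(Z)=\EE\mes\bigl\{(\theta,\theta')\in Z^2:\ \|\theta u-\theta'u'\|_\T\le W^{-1}\bigr\}.$$
\end{Le}

\begin{proof}
For a suitable function $\zeta$ of modulus $1$,
$$
\int_Z|S_n|=\sum_{w\in\Z^d}\PP(v=w)H(w),\qquad H(w)=\EE\int_Z\zeta(\theta)e(\theta\langle u,w\rangle)\,d\theta.
$$
Fix a Schwartz function $\Phi\ge0$ whose Fourier transform is supported in $|x|\le1$ and such that $\Phi(v/W)\ge1$ for all values of $v$. By Cauchy's inequality the square of the last sum is at most
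$$\max_w\PP(v=w)\sum_w\Phi(w/W)|H(w)|^2.$$
Expand $|H(w)|^2$. By Poisson's formula, $\sum_w\Phi(w/W)e(\langle x,w\rangle)$ is $O(W^d)$ and vanishes for $\|x\|_\T>W^{-1}$. It remains to put $x=\theta u-\theta'u'$.
\end{proof}

\section{Estimates of the integrals of $S_n(\theta)$}\label{integrals}

Put $\delta=c_0/100$ and
$$\M(R)=\Bigl\{\theta\in\T:\ \Bigl|\theta-\frac aq\Bigr|\le\frac Rn\ \mbox{ for some }a\in\Z,\ 1\le q\le R\Bigr\}.$$
We take $\epsilon$ sufficiently small in terms of $\pi$ and $\eta$. We begin with the points far from all fractions of small denominator.

\begin{Le}\label{minor}
One has
$$\int_{\T\setminus\M(n^\delta)}|S_n(\theta)|\,d\theta\ll n^{-1-\delta/4}.$$
\end{Le}

\begin{proof}
Let $Z=\T\setminus\M(n^\delta)$, $\gamma'=\gamma_L$ and $\gamma''=\mu\gamma_R$. Then $U=n^{0.3+O(\epsilon)}$ and $W=n^{0.7+O(\epsilon)}$, so $U^2/W\to0$. Applying \eqref{flat} to $\RR$ with $\mu$ fixed, and to $\LL$, we obtain
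\begin{equation}\label{flat2}
W^d\max_w\PP(v=w)\ll n^{O(\epsilon)},\qquad\max_x\PP(\pr u=x)\ll U^{-4}n^{O(\epsilon)}.
\end{equation}
Let $\theta,\theta'\in Z$ satisfy
\begin{equation}\label{near}
|\theta u-\theta'u'-m|\le W^{-1},\qquad m\in\Z^d.
\end{equation}

\emph{1. The case $u=u'$.} The integer bivector $m\wedge u$ is $O(U/W)$ and hence zero. As $u$ is primitive, $m\in\Z u$, and $\theta-\theta'=O(1/n)$ in $\T$. By \eqref{flat2} this case contributes $\ll n^{-1}U^{-4}n^{O(\epsilon)}=n^{-2.2+O(\epsilon)}$ to $\mathcal N(Z)$.

\emph{2. The case $u\ne u'$.} The two vectors are positive and primitive, so they span a plane $\Pi$. Let $\Delta$ be the covolume of the lattice $\Lambda=\Pi\cap\Z^d$, and let $q$ be the index of $\Z u+\Z u'$ in $\Lambda$. The Euclidean norm of $u\wedge u'$ is $q\Delta$, so $q\ll U^2/\Delta$.

The integer trivector $m\wedge u\wedge u'$ is $O(U^2/W)$ and hence zero. Thus $m\in\Lambda$. The map $(\theta,\theta')\mapsto\theta u-\theta'u'$ is a homomorphism of $\T^2$ onto $\Pi/\Lambda$, and so preserves the normalized measure. The solutions of \eqref{near} therefore have measure $\ll W^{-2}\Delta^{-1}$.

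Further, $m\wedge u'=\frac aq\,u\wedge u'$ for an integer $a$. Taking the exterior product of \eqref{near} with $u'$, we get
$$\Bigl|\theta-\frac aq\Bigr|\ll\frac{U}{Wq\Delta}\ll\frac{U^2}{n\Delta}.$$
Since $\theta\notin\M(n^\delta)$, a solution exists only if $\Delta\ll U^2n^{-\delta}$.

It remains to average $\Delta^{-1}$ under this restriction. Put $x=\pr u$ and $x'=\pr u'$. There are $O(U^4)$ pairs of proportional vectors of size $O(U)$ in $\N^4$, and for these we use $\Delta\ge1$. For any other pair let $\Delta'$ be the covolume of the lattice of integer points in the plane of $x,x'$. The Pl\"ucker coordinates of $x,x'$ are among those of $u,u'$, so $\Delta'\le\Delta$.

A plane lattice of covolume $\asymp D$ has a basis $b_1,b_2$ with $|b_1||b_2|\ll D$. Hence $\Z^4$ contains $\ll D^4\log2D$ such lattices. If one of them contains two independent vectors of size $O(U)$, then it contains $\ll U^2/D$ vectors of that size. So the sum of $1/\Delta'$ over the pairs with $\Delta'\asymp D$ is $\ll U^4D\log2D$. Summing over powers of two $D\ll U^2n^{-\delta}$ and using \eqref{flat2}, we bound the contribution of this case by
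$$W^{-2}U^{-8}n^{O(\epsilon)}\bigl(U^4+U^6n^{-\delta}\log n\bigr)\ll n^{-2-\delta+O(\epsilon)}.$$
The assertion now follows from Lemma \ref{CS} and \eqref{flat2}.
\end{proof}

Closer to the rationals a loss of $n^{O(\epsilon)}$ is too large, so we use only short segments.

\begin{Le}\label{middle}
If $R_0$ is large enough and $R_0\le R\le n^\delta$, then
$$\int_{\M(2R)\setminus\M(R)}|S_n(\theta)|\,d\theta\ll n^{-1}R^{-1/4}.$$
\end{Le}

\begin{proof}
Let $Z=\M(2R)\setminus\M(R)$. Let $i$ be the least integer for which $Y=X^{2^i-1}\ge R^{1/c_0}$. Then $Y\ll R^{2/c_0}\le n^{0.02}$. Since $2^{J_1}>m_1/4$, we have $i<J_1\le J_2$. Take $\gamma''\in\Xi_{2^{i-1}}\cdots\Xi_1$, the final segment of $\RR$ of size $Y$. Then
$$\gamma'=\gamma_a\kappa\gamma_b,\qquad\gamma_a\in\Xi_1\cdots\Xi_{2^{i-1}},\quad\gamma_b\in\Xi_{2^i},$$
where $\gamma_a,\kappa,\gamma_b$ are independent, and $\gamma_a,\gamma_b$ run over segments of size $\asymp Y$. By Theorem \ref{alphabet}(b) and \eqref{flat},
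\begin{equation}\label{flat3}
W\gg Y^{1-\epsilon}\ge R^4,\qquad W^d\max_w\PP(v=w)\ll R^{O(\epsilon)}.
\end{equation}

Write a point of $Z$ as $\theta=a/q+\beta$ with $(a,q)=1$, $q\le2R$ and $|\beta|\le2R/n$, and put $K=1+n|\beta|$. Then $\max(q,K)>R$. Suppose that $\|\theta u-\theta'u'\|_\T\le W^{-1}$, where $\theta'=a'/q'+\beta'$. Then
$$\Bigl\|\frac aqu-\frac{a'}{q'}u'\Bigr\|_\T\ll\frac RW\ll R^{-3}.$$
The left side is a multiple of $1/(qq')\ge1/(4R^2)$, so it is zero. As $u$ and $u'$ are primitive, we conclude that
\begin{equation}\label{system}
q'=q,\qquad a'u'\equiv au\!\!\pmod q,\qquad|\beta u-\beta'u'|\le W^{-1}.
\end{equation}
Given $\theta,u,u'$, the system \eqref{system} determines $a'$ modulo $q$ and confines $\beta'$ to an interval of length $O(1/n)$.

Fix $\theta$ and $u$. We estimate the probability that \eqref{system} is solvable for $u'=\gamma_b^t\kappa^t\gamma_a^tu_*$. The last condition in \eqref{system} shows that the angle between $u$ and $u'$ is $O(1/K)$. By Theorem \ref{alphabet}(c), the angle between $u'$ and $\gamma_b^tu_*$ is $\ll Y^{-c_0}\le1/R\ll1/K$. So $\pr(\gamma_b^tu_*)$ lies in a fixed tube of length $O(Y^{1+\epsilon})$ and radius $O(Y^{1+\epsilon}/K)$. This tube has $\ll Y^{4+4\epsilon}K^{-3}$ integer points. By \eqref{flat}, this condition on $\gamma_b$ has probability $\ll K^{-3}R^{O(\epsilon)}$.

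Now fix $\gamma_b$ and $\kappa$ too. The congruence in \eqref{system} leaves at most $q$ classes modulo $q$ for $\gamma_a^tu_*$. It therefore leaves $\ll q(Y^{1+\epsilon}/q)^4$ values for $\pr(\gamma_a^tu_*)$. By \eqref{flat}, this has probability $\ll q^{-3}R^{O(\epsilon)}$. Consequently
$$
\mathcal N(Z)\ll\frac{R^{O(\epsilon)}}n\int_Z\frac{d\theta}{(qK)^3}\ll\frac{R^{O(\epsilon)}}{n^2}\Bigl(\sum_{q>R}\frac1{q^2}+\frac1{R^2}\Bigr)\ll\frac{R^{-1+O(\epsilon)}}{n^2}.
$$
Lemma \ref{CS} and \eqref{flat3} complete the proof.
\end{proof}

Let $\mathfrak N$ be the union of the arcs $|\theta-a/Q|\le R_0/n$, $0\le a<Q$. These arcs are disjoint, and $\mathfrak N\supseteq\M(R_0)$.

\begin{Le}\label{major}
If $R_0$ is large enough, then
$$\int_{\mathfrak N}S_n(\theta)e(-n\theta)\,d\theta\gg n^{-1}.$$
\end{Le}

\begin{proof}
Sum over $a$ and use \eqref{x}. The integral becomes $\EE\bigl[Q\,\mathbf 1_{x_0\equiv n\,(Q)}\,\mathcal J\bigr]$, where $\mathcal J$ is the real number
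$$
\mathcal J=\int_{|\beta|\le R_0/n}e(\beta(x_0-n))\,\EE_k\,e\Bigl(\frac{\beta x_1k}{L_\xi}\Bigr)\,d\beta
$$
and $\EE_k$ is the average over $k$ for fixed $\gamma_L,\xi,\gamma_R$. Comparing a Riemann sum with its integral, we find that this average equals $\int\varphi(t)e(\beta x_1t)\,dt+O(R_0/L_\xi)$. The integral over $t$ is $O(|\beta n|^{-2})$. We extend the integration to all real $\beta$ and apply Fourier inversion. Since $L_\xi\ge R_0^3$, we get
$$\mathcal J=\frac1{x_1}\varphi\Bigl(\frac{n-x_0}{x_1}\Bigr)+O\Bigl(\frac1{nR_0}\Bigr).$$
For large $R_0$ we have $0<x_0\le n/2$, so $\mathcal J\gg1/n$ by the choice of $\varphi$. Finally, $Q\,\PP(x_0\equiv n\bmod Q)\gg1$ by Lemma \ref{local}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}

\begin{proof}[Proof of Theorem \ref{arith}]
Substitute Lemmas \ref{minor}--\ref{major} into \eqref{circle}, using Lemma \ref{middle} with $R=R_0,2R_0,4R_0,\ldots$. This gives
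$$n\,\PP(\mathbf x=n)\ge c'-O(R_0^{-1/4})-O(n^{-\delta/4}),$$
where $c'>0$ and the implied constants do not depend on $R_0$. Fix $R_0$ so large that $\PP(\mathbf x=n)\ge c'/(2n)$ for all large $n$.

Let $\F$ consist of $\eta$, the elements of $\A$, and the loops $\eta\xi(I+N)^{Qk}\eta$ with $\xi\in\mathcal X$ and $\varphi(k/L_\xi)>0$. This set is finite and does not depend on $n$. The vector
$$\lambda=\eta^{k_0}\gamma_L\mu\gamma_R\eta e_1$$
has the form \eqref{lambda}, and $\langle u_0,\lambda\rangle=\mathbf x$. For fixed $\mu$, this vector determines $\gamma_L$ and $\gamma_R$ by \eqref{inj}. So each value of $\lambda$ has probability at most $(\#\LL\,\#\RR)^{-1}\ll n^{-d+O(\epsilon)}$. Hence $\gg n^{d-1-O(\epsilon)}$ values have $\mathbf x=n$. It remains to take $\epsilon$ small in terms of $\epsilon_0$.
\end{proof}

In the rest of this section constants may depend on $\F$ and on a fixed vector $\tau_0\in\Theta$.

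\begin{Le}\label{geometry}
Let $\lambda$ have the form \eqref{lambda} with $\langle u_0,\lambda\rangle=n$, and let $M=M(\lambda,\tau_0)$.
\begin{enumerate}
\item[(a)] The exchange $T_{\pi,\lambda}$ is cyclic.
\item[(b)] The surfaces $\operatorname{diag}(1/t,\,t/n)M$, $1\le t\le n$, lie in a compact subset of the stratum which does not depend on $\lambda$ or $n$.
\item[(c)] There is $c_1>0$, independent of $\lambda$ and $n$, with the following property. Let a path on $M$ join singular points and have non-zero holonomy. If its horizontal variation is $x$ and its vertical variation is at most $y$, where $1\le y\le c_1n$, then $xy\ge c_1n$.
\end{enumerate}
\end{Le}

\begin{proof}
(a) Write $\lambda=\gamma e_1$. Apply Lemma \ref{facts}(b) with $w=e_1+\nu(1,\ldots,1)$ and small $\nu>0$. Under $T_{\pi,\gamma w}$ the interval $[0,1+\nu)$ moves rigidly through $|\lambda|$ disjoint positions and comes back shifted by $O(\nu)$. Its itinerary does not depend on $\nu$. Letting $\nu\to0$, we see that the point $1/2$ has least period $|\lambda|$ under $T_{\pi,\lambda}$.

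(b) For $0\le i<s$ put $\lambda^{(i)}=\gamma_{i+1}\cdots\gamma_se_1$ and $\tau^{(i)}=(\gamma_1\cdots\gamma_i)^{-1}\tau_0$. Then $M=M(\lambda^{(i)},\tau^{(i)})$. The loops are framed, so $\lambda^{(i)}\in\eta\R_{\ge0}^d$ and $\tau^{(i)}\in\K\cup\{\tau_0\}$. Hence the pairs $(\lambda^{(i)}/|\lambda^{(i)}|,\tau^{(i)}/|\tau^{(i)}|)$ lie in a fixed compact subset of $\R_{>0}^d\times\Theta$. Comparing areas, we get $|\lambda^{(i)}||\tau^{(i)}|\asymp n$. The numbers $|\lambda^{(i)}|$ descend from $\asymp n$ to $\asymp1$ by steps of bounded ratio. So every $t\in[1,n]$ is comparable to one of them, and (b) follows.

(c) By (b), all saddle connections on these surfaces have length at least some fixed $\sigma\in(0,1]$. Our path can be tightened to a chain of saddle connections, which is non-empty because the holonomy is not zero. Thus $x/t+yt/n\ge\sigma$ for $1\le t\le n$. Take $t=\sigma n/(2y)$ and $c_1=\sigma^2/4$.
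\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{arith} with $u_0=(1,\ldots,1)$, and take any $\tau_0\in\Theta$. The resulting exchanges $T$ are cyclic by Lemma \ref{geometry}(a), and $\min\lambda_\alpha\gg n$.

Suppose that \eqref{bad} fails, and take $k,p,p'$ violating it with the least $k$. Then $T^i(p')\notin P$ for $i<k$. On $M(\lambda,\tau_0)$ go vertically from the singular point below $p'$ to $T^k(p')$, then along the base to $p$, and then up to the singular point above $p$. The horizontal variation of this path is $|T^k(p')-p|$. Its vertical variation equals its vertical holonomy, which is positive and at most $C(k+1)$ for a constant $C\ge1$. If $c$ is small enough, this contradicts Lemma \ref{geometry}(c) with $y=C(k+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Every component $\mathcal C$ contains a surface consisting of a single horizontal cylinder \cite{KZ}. Scale its height to $1$, and shear it horizontally so that no saddle connection is vertical. By Lemma \ref{facts}(f) it equals $M(\lambda',\tau_0)$ for some permutation $\pi$ of $d$ letters and of genus $g$. The vertical parts of its relative periods are integers, so $\tau_0\in\Z^d$.

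For every $\lambda>0$ the surface $M(\lambda,\tau_0)$ lies in $\mathcal C$, and the height above the base is a well-defined function on it modulo $1$. The level set of height $1/2$ is made of horizontal segments of the rectangles, glued in a way which depends only on $\tau_0$. It is connected for $\lambda=\lambda'$, hence for all $\lambda$. The vector $u_0=-\Omega\tau_0$ is primitive. Indeed, if $m>1$ divided all the heights of the rectangles, the height would be well defined modulo $m$, and the level set would be disconnected.

Apply Theorem \ref{arith} with this $u_0$ and with $\epsilon_0/2$. For each resulting $\lambda$, the surface $M=M(\lambda,\tau_0)$ has integer periods and area $\langle u_0,\lambda\rangle=n$. So it is tiled by $n$ squares. It has one horizontal band by the last paragraph, and one vertical band by Lemma \ref{geometry}(a). Let $(x,y)$ be the holonomy of a saddle connection. Either $\max(1,|y|)>c_1n$, or Lemma \ref{geometry}(c) gives $|x|\max(1,|y|)\ge c_1n$. Thus $\rho(M)\ge c_1n$.

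Finally, each vector $(\lambda_\alpha/n,(\tau_0)_\alpha)$ is the holonomy of a path of bounded length between singular points of $\operatorname{diag}(1/n,1)M$. By Lemma \ref{geometry}(b) this surface has $O(1)$ such holonomies. So each $M$ comes from $O(1)$ vectors $\lambda$, and the count follows.
\end{proof}

\section{The alphabet and Hensley's method}\label{hensley}

It remains to prove Theorem \ref{alphabet}. Hensley \cite{Hensley} counted continued fractions by combining the divergence of a Dirichlet series with the almost multiplicativity of continuants; see \cite{FK} for arbitrary alphabets. A weak form of this argument is enough here. The divergence comes from the following lemma.

\begin{Le}\label{often}
There is $c_2>0$ such that, for almost every $\lambda$, the path of the induction has infinitely many beginnings $\gamma$ which end with $\eta$ and contain at least $c_2\log\|\gamma\|$ non-overlapping copies of $\eta$.
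\end{Le}

\begin{proof}
Group consecutive arrows of the same type into one step. By Zorich's theorem \cite{Zorich} (see also \cite{Viana,Yoccoz}), the accelerated induction has an ergodic invariant probability measure equivalent to Lebesgue measure, and the logarithm of the norm of one step is integrable. Apply the ergodic theorem. For almost every $\lambda$, a fixed positive proportion of the first $m$ steps start a copy of $\eta$, while the matrix of these steps has logarithmic norm $O(m)$. Each copy of $\eta$ overlaps a bounded number of others and covers a bounded number of steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alphabet}]
Let $\mathcal G$ be the set of framed loops $\gamma$ which contain at least $c_2\log\|\gamma\|$ non-overlapping copies of $\eta$. By Lemma \ref{often}, almost every $\lambda\in\eta\R_{>0}^d$ belongs to infinitely many cones $\gamma\R_{>0}^d$ with $\gamma\in\mathcal G$. By Lemma \ref{facts}(b), such a cone occupies a proportion $\ll\|\gamma\|^{-d}$ of the simplex. The Borel--Cantelli lemma gives
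\begin{equation}\label{diverge}
\sum_{\gamma\in\mathcal G}\|\gamma\|^{-d}=\infty.
\end{equation}
Put $\sigma=1/(b^2d)$. Every row sum and every column sum of a framed loop $\gamma$ is at least $\sigma\|\gamma\|$. By \eqref{diverge}, there are arbitrarily large $X$ for which the set
$$\A=\{\gamma\in\mathcal G:\ X<\|\gamma\|\le(1+\sigma)X\}$$
has at least $X^{d-\epsilon}$ elements. This set is finite, because each arrow increases the norm.

Attaching an arrow at either end of $\gamma\in\A$ adds one row or one column to another. The norm then exceeds $(1+\sigma)X$. This proves (a).

For $\gamma\in\A^\ell$ we have $(\sigma X)^\ell\le\|\gamma\|\le(2X)^\ell$. This proves (b) when $X$ is large.

For (c) we use the Hilbert projective metric on positive vectors. The transposed matrices of arrows do not increase it. The positive matrix $\eta^t$ has an image of finite diameter and contracts the metric by a factor $\vartheta<1$ \cite{Birkhoff}. A word $\gamma\in\A^\ell$ contains at least $c_2\ell\log X$ non-overlapping copies of $\eta$. So $\gamma^t\R_{>0}^d$ has diameter $O(\vartheta^{c_2\ell\log X})$, and the same bound holds for angles. Thus (c) holds with $c_0=\min\{\frac15,\,c_2\log(1/\vartheta)\}$.
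\end{proof}

\end{document}
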